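\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\qed}{\hspace*{\fill} \rule{7pt}{7pt}}
\newcommand{\op}{\overline{p}}
\newcommand{\Ex}{\mathcal{E}}

\begin{document}
\title{Induced Subgraphs, Quasi-Randomness\\ and a Conjecture of Simonovits and S\'os}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that every set of vertices of a graph $G$ spans about as many induced copies of a fixed graph $H$ as it would in $G(n,p)$. Simonovits and S\'os conjectured that if $H$ has at least four vertices, then $G$ must be quasi-random. Shapira and Yuster obtained this conclusion from a stronger hypothesis, which prescribes the location of each vertex of $H$.

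We show that the conjecture is false as stated, but that for {\bf every} graph $H$ on $h\ge4$ vertices it holds for all but finitely many values of $p$. There are only $O(\sqrt{h\log h})$ exceptional values, and they are all algebraic. There are none when $h=4$, and none for almost every $H$. When $h$ is even, none of them is rational. Exactly six graphs on five vertices have an exceptional value, one of them being a $4$-cycle together with an isolated vertex.
\end{abstract}

\section{Introduction}

\subsection{Background and basic definitions}

The theory of quasi-random graphs, which goes back to Thomason \cite{T} and to Chung, Graham and Wilson \cite{CGW}, asks which statistics of $G(n,p)$ are strong enough to imply the others. This paper deals with the statistics of the induced copies of one fixed graph.

We write $a=b\pm\epsilon$ for $|a-b|\le\epsilon$. An $n$-vertex graph $G$ is {\em $(p,\zeta)$-quasi-random} if every $U\subseteq V(G)$ spans $\frac12p|U|^2\pm\zeta n^2$ edges. It is {\em $p$-quasi-random} if this holds with $\zeta=o(1)$. Throughout, $0<p<1$, and $H$ is a graph on the vertex set $[h]$ with degrees $d_1,\ldots,d_h$ and edge density $\rho=e(H)/\binom h2$. We call $H$ {\em trivial} if it is complete or edgeless. Put
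\[
\delta_H(p)=p^{e(H)}(1-p)^{\binom h2-e(H)}.
\]
For non-trivial $H$ this function increases up to $\rho$ and decreases afterwards. Hence each $p\neq\rho$ has a unique {\em conjugate} $\op\ne p$ with $\delta_H(\op)=\delta_H(p)$. If $p=\rho$ or $H$ is trivial, we put $\op=p$. Counts of induced copies of $H$ cannot distinguish $G(n,p)$ from $G(n,\op)$.

We use the notation of \cite{SY}. Let $H^*[U]$ be the number of labeled induced copies of $H$ inside $U$. For disjoint sets $U_1,\ldots,U_h$ and a permutation $\sigma$ of $[h]$, let $H^*_\sigma[U_1,\ldots,U_h]$ be the number of labeled induced copies in which each vertex $i$ is mapped into $U_{\sigma(i)}$. Let $H^*[U_1,\ldots,U_h]$ be the sum of these $h!$ numbers.

\subsection{Quasi-randomness and the induced copies of a single graph}

Simonovits and S\'os \cite{SSn} proved that if $H$ has an edge and every vertex set of $G$ spans the expected number of {\em not necessarily induced} copies of $H$, then $G$ is $p$-quasi-random. That result is by now well understood. Conlon, Fox and Sudakov \cite{CFS} proved it with polynomial bounds, and Yue \cite{Y} with linear ones.

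For induced copies there are three natural conditions. In the last two, $U_1,\ldots,U_h$ range over all disjoint vertex sets of a common, arbitrary size $m$.
\begin{itemize}
\item[${\cal Q}'_H$:] $H^*[U]=\delta_H(p)|U|^h+o(n^h)$ for all $U\subseteq V(G)$.
\item[${\cal Q}_H$:] $H^*[U_1,\ldots,U_h]=h!\,\delta_H(p)m^h+o(n^h)$.
\item[${\cal P}^*_H$:] $H^*_\sigma[U_1,\ldots,U_h]=\delta_H(p)m^h+o(n^h)$ for every $\sigma$.
\end{itemize}
Property ${\cal Q}_H$ follows from ${\cal Q}'_H$ by inclusion-exclusion, and from ${\cal P}^*_H$ by summing over $\sigma$. The main theorem of Shapira and Yuster is the following; see Janson \cite{J} for a proof by graph limits.

\begin{theo}[Shapira and Yuster \cite{SY}]\label{thSY}
For every $H$ with $h\geq 2$, a graph satisfying ${\cal P}^*_H$ is $p$-quasi-random or $\op$-quasi-random.
\end{theo}

We ask when ${\cal P}^*_H$ can be replaced here by the weaker property ${\cal Q}_H$.

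\begin{definition}[$\Ex(H)$]
The graph $H$ is {\em $p$-forcing} if for every $\zeta>0$ there are $\epsilon>0$ and $n_0$ such that every graph on $n\ge n_0$ vertices that satisfies ${\cal Q}_H$ with error $\pm\epsilon n^h$ is $(p,\zeta)$-quasi-random or $(\op,\zeta)$-quasi-random. We denote by $\Ex(H)$ the set of all $p\in(0,1)$ for which $H$ is not $p$-forcing.
\end{definition}

Using ${\cal Q}'_H$ in this definition gives the same set; see Lemma \ref{reduce}. Simonovits and S\'os \cite{SSi} proved that $\Ex(H)$ is empty when $H$ is regular, and that it is non-empty for the path on three vertices. They conjectured that $\Ex(H)$ is empty whenever $h\ge4$, and they reduced the question for a given $H$ to a system of polynomial equations. The conjecture is recorded as open in \cite{SY} and \cite{J}, and we are not aware of later progress on it.

\subsection{The main results}

Our main result is that, apart from finitely many densities, Theorem \ref{thSY} holds under the weaker hypothesis.

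\begin{theo}[Main result]\label{thmain}
For every graph $H$ on $h\ge4$ vertices, $\Ex(H)$ is a finite set of algebraic numbers, of size $O(\sqrt{h\log h})$. For every $p$ outside this set, a graph satisfying ${\cal Q}_H$ is $p$-quasi-random or $\op$-quasi-random.
\end{theo}

The exceptional set cannot be removed from the statement, as the next theorem shows. We write $+$ for disjoint union. The {\em fork} is $K_{1,3}$ with one edge subdivided, and the {\em banner} is $C_4$ with a pendant edge.

\begin{theo}\label{thsmall}
If $h=4$, then $\Ex(H)$ is empty. If $h=5$, then $\Ex(H)$ is non-empty if and only if $H$ or its complement is $C_4+K_1$, the fork or the banner. In particular, the conjecture of Simonovits and S\'os is false.
\end{theo}

The counterexample for $H=C_4+K_1$ is explicit. Set
\begin{equation}\label{example}
x=\sqrt{\frac{7+3\sqrt6}5},\qquad w=\sqrt{\frac{3+2\sqrt6}5},\qquad p=\frac{w-1}{x-1}\approx0.370,\qquad s=\frac{px}w\approx0.499 .
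\end{equation}
Split $n$ vertices into two halves. Choose edges independently, with probability $p$ inside each half and with probability $s$ between the halves. With high probability this graph satisfies ${\cal Q}'_H$, and it is not quasi-random with any density.

Our last two theorems show that such examples are rare in two further senses.

\begin{theo}\label{thrandom}
All but an $O(h^{-1/4}\log h)$ fraction of the graphs $H$ on $[h]$ have $\Ex(H)=\emptyset$.
\end{theo}

\begin{theo}\label{thrational}
If $h\ge4$ is even, then every graph on $h$ vertices is $p$-forcing for every rational $p\in(0,1)$.
\end{theo}

These results do not determine $\Ex(H)$ for all graphs. We do not know whether any graph on six or more vertices has an exceptional density, or whether Theorem \ref{thrational} extends to odd $h\ge5$.

\subsection{Overview of the paper}

Everything rests on a key lemma, which describes $\Ex(H)$ in terms of the generating polynomials of the cuts of $H$. In Section \ref{SecMain} we state it and deduce Theorems \ref{thmain}, \ref{thsmall} and \ref{thrandom}.

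The key lemma is proved in Section \ref{SecKey}. The first step is the reduction of Simonovits and S\'os \cite{SSi} to graphs with two types of vertices, which Janson \cite{J} also treats in the language of graph limits. We include a proof of it. The second step is a convexity argument, showing that the two types have the same internal density.

Theorem \ref{thrational} is proved in Section \ref{SecRat}, by computing valuations at a prime that divides the denominator of $p$.

\section{Proof of Main Result}\label{SecMain}

\subsection{The Key Lemma}

For $A\subseteq[h]$, let $\partial(A)$ be the number of edges of $H$ with exactly one end in $A$. Define
\[
S_k(x)=\sum_{|A|=k}x^{\partial(A)},\qquad Z_k(x)=S_k(x)\Big/\binom hk .
\]
Note that $Z_k=Z_{h-k}$, and that
\[
S_1(x)=\sum_i x^{d_i},\qquad S_2(x)=\sum_{i<j}x^{d_i+d_j-2a_{ij}},
\]
where $(a_{ij})$ is the adjacency matrix of $H$.

\begin{definition}
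A real number $x>0$, $x\ne1$, is {\em critical} for $H$ if there is a $w>0$ such that
\begin{equation}\label{crit}
Z_k(x)=w^{k(h-k)}\qquad\mbox{for all }0\le k\le h .
\end{equation}
In that case we put $y(x)=(w-1)/(x-1)$.
\end{definition}

The equation for $k=1$ determines $w$ from $x$. If $H$ is non-trivial, then $Z_1(x)$ lies strictly between $1$ and $x^{h-1}$, so $0<y(x)<1$.

\begin{lemma}[The Key Lemma]\label{key}
Let $h\ge4$. If $H$ is trivial, then $\Ex(H)=\emptyset$. Otherwise $\Ex(H)$ consists of the numbers $y(x)$ and their conjugates, where $x$ ranges over the critical numbers of $H$.
\end{lemma}

\subsection{Proof of Theorem \ref{thmain}}

A critical number satisfies $Z_1(x)^{2(h-2)}=Z_2(x)^{h-1}$. We first show that this is a genuine restriction on $x$. Let $D$ be the difference between the largest and the smallest degree of $H$. Since $H$ cannot have both a vertex of degree $0$ and a vertex of degree $h-1$, we have $D\le h-2$.

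\begin{lemma}\label{notident}
If $H$ is non-trivial and $h\ge4$, then the polynomials $Z_1^{2(h-2)}$ and $Z_2^{h-1}$ are distinct.
\end{lemma}

\paragraph{Proof:} Suppose they are equal. If $H$ is $d$-regular, then $Z_1=x^d$ is a monomial while $Z_2=(1-\rho)x^{2d}+\rho x^{2d-2}$ is not, a contradiction. So $D\ge1$, and $Z_1$ has exactly $D$ non-zero complex roots, counted with multiplicity.

If one of these roots has multiplicity $t$, then $h-1$ divides $2(h-2)t$, and hence divides $2t$. As $D<h-1$, there is only one non-zero root, and its multiplicity is $t=(h-1)/2$. This root is rational, being unique, and it is negative, since the coefficients of $Z_1$ are non-negative. Therefore $Z_1=x^d(1-r+rx)^t$ for some integer $d$ and some rational $0<r<1$.

Let $b\ge2$ be the denominator of $r$. The leading coefficient $hr^t$ of $S_1$ is an integer, so $b^t$ divides $h=2t+1$. Thus $b\ge3$ and $3^t\le2t+1$. This gives $t=1$ and $h=3$, a contradiction. \qed

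\bigskip

We will use the following consequence of the theorem of Erd\H{o}s and Tur\'an \cite{ET}. A polynomial $a_0+\cdots+a_Nx^N$ with $a_0a_N\ne0$ has at most
\[
16\Big(N\log\frac{|a_0|+\cdots+|a_N|}{\sqrt{|a_0a_N|}}\Big)^{1/2}
\]
positive roots.

\begin{lemma}\label{count}
If $H$ is non-trivial and $h\ge4$, then the equation $Z_1(x)^{2(h-2)}=Z_2(x)^{h-1}$ has $O(\sqrt{(D+1)\log h})$ positive solutions.
\end{lemma}

\paragraph{Proof:} The function $2(h-2)\log Z_1-(h-1)\log Z_2$ vanishes at $1$, and by Lemma \ref{notident} it is not constant. Its derivative is $Q/(S_1S_2)$, where
\[
Q=2(h-2)S_1'S_2-(h-1)S_1S_2' .
\]
So $Q\ne0$, and by Rolle's theorem the number of solutions exceeds the number of positive roots of $Q$ by at most one.

The coefficients of $Q$ are integers, and their absolute values sum to at most $2h^5$. The exponents occurring in $Q$ lie in an interval of length $3D+2$. Divide $Q$ by the largest possible power of $x$ and apply the Erd\H{o}s--Tur\'an bound. \qed

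\paragraph{Proof of Theorem \ref{thmain}:} By Lemma \ref{key} we may assume that $H$ is non-trivial. By Lemma \ref{count} it has $O(\sqrt{h\log h})$ critical numbers, and each contributes at most two elements to $\Ex(H)$. By Lemma \ref{notident}, a critical $x$ is a root of a non-zero rational polynomial. Hence $x$, $w$, $y(x)$ and the conjugate of $y(x)$ are all algebraic. \qed

\subsection{Proof of Theorem \ref{thsmall}}

Passing to the complement of $H$ replaces $Z_k(x)$ by $x^{k(h-k)}Z_k(1/x)$. So $x$ is critical for $H$ if and only if $1/x$ is critical for its complement, and it suffices to consider one graph from each complementary pair. Below, $P_j$ is the path on $j$ vertices, and $x>0$, $x\ne1$.

For $h=4$, the number $x$ is critical exactly when $Z_1^4=Z_2^3$. There are five non-trivial cases.
\begin{itemize}
\item $K_2+2K_1$. Here $Z_1=(1+x)/2$ and $Z_2=(1+2x)/3$. The AM-GM inequality for $1,Z_2,Z_2,Z_2$ gives $Z_2^3<Z_1^4$.
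\item $P_3+K_1$. Here $Z_1=(1+x)^2/4$ and $Z_2=x(2+x)/3$. By AM-GM, both $x^2$ and $x((2+x)/3)^3$ are smaller than $Z_1^2$. Their product is $Z_2^3$, so $Z_2^3<Z_1^4$.
\item $K_{1,3}$. Here $Z_2=x^2$ and $Z_1=(3x+x^3)/4>x^{3/2}$.
\item $2K_2$. Here $Z_1=x$ and $Z_2=(1+2x^2)/3>x^{4/3}$.
\item $P_4$. With $t=x+1/x>2$ we have $Z_1^4=x^6((t+2)/4)^2$ and $Z_2^3=x^6((t+1)/3)^3$. Since $(t+1)/3>(t+2)/4>1$, we get $Z_2^3>Z_1^4$.
\end{itemize}
So no non-trivial graph on four vertices has a critical number.

For $h=5$, the number $x$ is critical exactly when $Z_1^3=Z_2^2$, that is, when $4S_1^3=5S_2^2$. Write
\[
4S_1^3-5S_2^2=x^a(x-1)^2R(x),\qquad R(0)\ne0 .
\]
The table lists the $17$ non-trivial graphs up to complementation, with the coefficients of $R$ starting from the leading one. The paw is a triangle with a pendant edge, the bull is a triangle with two disjoint pendant edges, and $K_4^-$ is $K_4$ minus an edge.

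\begin{center}\small
\begin{tabular}{l|l|l|l}
$H$ & $S_1$ & $S_2$ & $R$\\ \hline
$K_2+3K_1$ & $3+2x$ & $4+6x$ & $(32,28)$\\
$P_3+2K_1$ & $2+2x+x^2$ & $1+6x+3x^2$ & $(4,32,87,90,27)$\\
$2K_2+K_1$ & $1+4x$ & $2+4x+4x^2$ & $-(80,64,16)$\\
$K_3+2K_1$ & $2+3x^2$ & $1+9x^2$ & $(108,216,135,54,27)$\\
$K_{1,3}+K_1$ & $1+3x+x^3$ & $3x+6x^2+x^3$ & $(4,8,48,95,190,147,44,4)$\\
$P_4+K_1$ & $1+2x+2x^2$ & $4x+4x^2+2x^3$ & $(12,40,52,32,4)$\\
$P_3+K_2$ & $4x+x^2$ & $1+2x+5x^2+2x^3$ & $-(16,84,125,30,5)$\\
paw${}+K_1$ & $1+x+2x^2+x^3$ & $x+4x^2+5x^3$ & $(4,32,120,175,138,67,20,4)$\\
$K_{1,4}$ & $4x+x^4$ & $6x^2+4x^3$ & $(4,8,12,64,116,168,332,256)$\\
$P_5$ & $2x+3x^2$ & $2x+3x^2+4x^3+x^4$ & $-(5,50,97,68,20)$\\
$K_3+K_2$ & $2x+3x^2$ & $1+3x^2+6x^3$ & $-(72,108,45,10,5)$\\
$C_5$ & $5x^2$ & $5x^2+5x^4$ & $-(125,250,125)$\\
bull & $2x+x^2+2x^3$ & $3x^2+4x^3+3x^4$ & $(32,67,102,67,32)$\\
$K_4^-+K_1$ & $1+2x^2+2x^3$ & $2x^2+6x^3+2x^4$ & $(32,140,224,168,88,36,8,4)$\\ \hline
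$C_4+K_1$ & $1+4x^2$ & $8x^2+2x^4$ & $-(20,40,-36,-112,-60,-8,-4)$\\
fork & $3x+x^2+x^3$ & $x+5x^2+3x^3+x^4$ & $(4,15,44,54,48,-5)$\\
banner & $x+3x^2+x^3$ & $3x^2+5x^3+x^4+x^5$ & $-(5,16,46,36,1,-4)$
\end{tabular}
\end{center}

In the first fourteen rows all coefficients of $R$ have the same sign, so there is no critical number. In each of the last three rows there is exactly one sign change, and $R(1)\ne0$. By Descartes' rule each of these graphs has exactly one critical number. Lemma \ref{key} completes the proof. \qed

\bigskip

The example (\ref{example}) can be checked without the table. For $C_4+K_1$ and those values of $x$ and $w$,
\[
Z_1=\frac{1+4x^2}5=\frac{33+12\sqrt6}{25}=w^4,\qquad
Z_2=\frac{4x^2+x^4}5=\frac{243+102\sqrt6}{125}=w^6 .
\]

\subsection{Proof of Theorem \ref{thrandom}}

We will partition the graphs on $[h]$ into classes on which $S_1$ and $S_2$ are constant, but on which $S_3$ rarely takes any prescribed value. Assume that $h$ is large.

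Call two disjoint pairs of vertices {\em linked} if the edges of $H$ between them form a perfect matching. In a uniformly random graph this has probability $1/8$. Call $H$ {\em typical} if $D\le2\sqrt{h\log h}$ and every family of $\lfloor h/10\rfloor$ disjoint pairs contains three pairwise linked pairs.

By Chernoff's bound, the first condition fails with probability $O(1/h)$. For the second, fix a family of pairs. It contains $\Omega(h^2)$ triples, any two of which share at most one member. These triples are pairwise linked independently of each other, each with probability $8^{-3}$. There are at most $h^h$ families, so the second condition fails with probability $e^{-\Omega(h^2)}$.

Given any $H$, choose a maximal family of disjoint pairs, each consisting of two vertices of equal degree. Use a fixed rule that depends only on $(d_1,\ldots,d_h)$. Among these pairs, choose a maximal family of disjoint, pairwise linked triples $(P_t,Q_t,R_t)$, $1\le t\le N$. Use a fixed rule that depends only on the chosen pairs and on which of them are linked. If $H$ is typical, then at least $(h-D-1)/2$ pairs were chosen, and fewer than $h/10$ of them lie in no chosen triple. Hence $N\ge h/10$.

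A {\em switch} replaces the matching between $P_t$ and $Q_t$, or the one between $P_t$ and $R_t$, by the other perfect matching between the same two pairs. A switch changes no degree and no link between chosen pairs, so it does not affect the above choices. The graphs on $[h]$ therefore split into classes of size $4^N$, in which each index $t$ has four states. The polynomial $S_1$ is constant on a class. So is $S_2$, because the four vertex pairs affected by a switch have the same degree sum, and two of them are edges both before and after it.

Fix a class that contains a typical graph. By Lemma \ref{count}, there is a set of $O(h^{1/4}\log h)$ numbers that contains the critical numbers of all graphs in the class. Fix a number $x\ne1$ in this set. If $x$ is critical for a graph in the class, then $S_3(x)$ takes a value that is determined by $x$ and $S_1$. It remains to show that any given value is taken by only an $O(h^{-1/2})$ fraction of the class.

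We have $S_3(x)=\sum_{i<j<k}x^{d_i+d_j+d_k-2(a_{ij}+a_{ik}+a_{jk})}$. Two switchable vertex pairs inside one $3$-set share a vertex, and so belong to the same index $t$. Hence $S_3(x)$ is a constant plus $\sum_t\phi_t$, where $\phi_t$ depends only on the state of $t$.

We claim that no $\phi_t$ is constant. The only $3$-sets whose terms depend on both switches of $t$ are the eight transversals of $P_t,Q_t,R_t$. These have a common degree sum $d$. The three matchings form either two triangles or a hexagon, and each switch exchanges these two possibilities. With $X=x^{-2}$, the transversals contribute $x^d(2X^3+6X)$ in the first case and $x^d(6X^2+2)$ in the second. So the mixed second difference of $\phi_t$ with respect to its two switches is $\pm4x^d(X-1)^3\ne0$, which proves the claim.

For each $t$, split the four states into two couples so that $\phi_t$ takes two different values on the first couple. Choose a random graph from the class, and condition on the couple that contains each state. Except with probability $e^{-\Omega(h)}$, at least $N/4$ states lie in their first couple. Erd\H{o}s's form of the Littlewood--Offord inequality \cite{E} says that a sum of $M$ independent variables, each uniform on two distinct reals, takes any given value with probability $O(M^{-1/2})$. This gives the required bound $O(h^{-1/2})$.

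A union bound over $x$ and Lemma \ref{key} complete the proof. \qed

\section{Proof of the Key Lemma}\label{SecKey}

\subsection{Reduction to two types of vertices}

Given $u,v,s\in[0,1]$ and $A\subseteq[h]$, give a pair $ij$ the weight $w_{ij}=u$ if both its ends lie in $A$, the weight $v$ if neither does, and the weight $s$ otherwise. Let
\[
W_A(u,v,s)=\prod_{ij\in E(H)}w_{ij}\prod_{ij\notin E(H)}(1-w_{ij}).
\]
Consider the system
\begin{equation}\label{system}
\binom hk^{-1}\sum_{|A|=k}W_A(u,v,s)=\delta_H(p),\qquad k=0,\ldots,h .
\end{equation}
The equations for $k=h$ and $k=0$ say that $u,v\in\{p,\op\}$. We call a solution {\em constant} if $u=v=s$.

\begin{lemma}[cf.\ \cite{SSi,J}]\label{reduce}
If every solution of (\ref{system}) is constant, then $H$ is $p$-forcing. Otherwise there are arbitrarily large graphs that satisfy ${\cal Q}'_H$ and are not quasi-random with any density.
\end{lemma}

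The proof uses Szemer\'edi's Regularity Lemma \cite{Sz}, with the usual notions of a $\gamma$-regular pair and a $\gamma$-regular equipartition. It also uses three standard facts.
\begin{enumerate}
\item[(a)] If $U_1,\ldots,U_h$ are pairwise $\gamma$-regular and the density of $(U_{\sigma(i)},U_{\sigma(j)})$ is $w_{ij}\pm\gamma$, then $H^*_\sigma[U_1,\ldots,U_h]/\prod|U_i|$ differs from $\prod_{ij\in E(H)}w_{ij}\prod_{ij\notin E(H)}(1-w_{ij})$ by an amount that tends to $0$ with $\gamma$. This is the counting lemma; see \cite{AFKS}.
\item[(b)] For every $\gamma>0$ there is a $\beta>0$ such that every large graph on $N$ vertices contains $h$ disjoint sets of size at least $\beta N$ that are pairwise $\gamma$-regular and whose pairwise densities lie in an interval of length $\gamma$. Indeed, Tur\'an's theorem gives many pairwise regular classes in a regular partition. Color their pairs by rounded density and apply Ramsey's theorem, as in \cite{AFKS}.
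\item[(c)] For every $\zeta>0$ there is an $\eta>0$ such that the following holds \cite{SS}. If a large graph has an equipartition into $r\ge1/\eta$ classes, in which all but $\eta\binom r2$ pairs are $\eta$-regular with density $y\pm\eta$, then the graph is $(y,\zeta)$-quasi-random.
\end{enumerate}

\paragraph{Proof of Lemma \ref{reduce}:} Let $(u,v,s)$ be a non-constant solution. Take a random graph on two classes of size $n/2$, with edge probabilities $u$ and $v$ inside the classes and $s$ between them. If $U$ meets the classes in $a$ and $b$ vertices, then the expectation of $H^*[U]$ is
\[
\sum_Aa^{|A|}b^{h-|A|}W_A(u,v,s)+O(n^{h-1})=\delta_H(p)(a+b)^h+O(n^{h-1}).
\]
Changing one pair of vertices changes $H^*[U]$ by $O(n^{h-2})$. By Azuma's inequality, a deviation of $n^{h-1/4}$ has probability $e^{-\Omega(n^{3/2})}$. So with high probability ${\cal Q}'_H$ holds for all $2^n$ sets $U$. The three densities inside and between the classes tend to $u,v,s$, so the graph is not quasi-random.

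Now suppose that all solutions are constant. Given $\zeta$, take $\eta$ from (c), with $\eta<|p-\op|/2$ if $p\ne\op$. By compactness there is a $\tau>0$ such that every triple satisfying (\ref{system}) to within $\tau$ is coordinatewise within $\eta$ of $(p,p,p)$ or of $(\op,\op,\op)$. Choose $\gamma$ so that the error in (a) is at most $\tau/2$. Take $\beta$ from (b), and let $\xi$ be sufficiently small in terms of $\beta,\gamma,\eta$.

Let $G$ be a large graph satisfying ${\cal Q}_H$ with error $\epsilon n^h$. By averaging over subsets of size $m$, any disjoint sets of size at least $m$ satisfy
\begin{equation}\label{unequal}
H^*[U_1,\ldots,U_h]\Big/\prod|U_i|=h!\,\delta_H(p)\pm\epsilon(n/m)^h .
\end{equation}
Take a $\xi$-regular equipartition $V_1,\ldots,V_r$ of $G$, where $r\ge1/\xi$ is bounded in terms of $\xi$. In each $V_i$ choose sets $U_{i,1},\ldots,U_{i,h}$ as in (b), with densities $u_i\pm\gamma$.

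Suppose that $(V_i,V_j)$ is $\xi$-regular with density $s_{ij}$. Then every pair $(U_{i,a},U_{j,b})$ is $\gamma$-regular with density $s_{ij}\pm\gamma$. For each $k$, apply (a) and (\ref{unequal}) to $U_{i,1},\ldots,U_{i,k},U_{j,k+1},\ldots,U_{j,h}$. If $\epsilon$ is small enough, this shows that $(u_i,u_j,s_{ij})$ satisfies (\ref{system}) to within $\tau$. So $u_i$, $u_j$ and $s_{ij}$ are all within $\eta$ of $p$, or all within $\eta$ of $\op$.

Label $V_i$ by whichever of $p,\op$ is closer to $u_i$. A regular pair joins two classes with the same label. Since at most $\xi\binom r2$ pairs are irregular, all but at most $\xi r$ classes have the same label $y$. Hence all but $\eta\binom r2$ pairs are $\eta$-regular with density $y\pm\eta$, and (c) applies. \qed

\subsection{Solving the system}

Suppose that $H$ is trivial. Then $u=v=p$, and the equation for $k=1$ gives $s=p$. This proves the first part of Lemma \ref{key}. From now on $H$ is non-trivial.

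The next lemma relies mainly on the equations for $k=0,1,h-1,h$. Wang, Wang and Yue \cite{WWY} used the same four indices, together with a different inequality, in a related problem on non-induced copies.

\begin{lemma}\label{equal}
Every solution of (\ref{system}) has $u=v$.
\end{lemma}

\paragraph{Proof:} Suppose that $u\ne v$. Then $u$ and $v$ are conjugate, and $\rho$ lies strictly between them. Dividing the equations for $k=1$ and $k=h-1$ by $\delta_H(p)=\delta_H(u)=\delta_H(v)$, we get
\begin{equation}\label{degree}
\frac1h\sum_{i=1}^h\Big(\frac sy\Big)^{d_i}\Big(\frac{1-s}{1-y}\Big)^{h-1-d_i}=1\qquad\mbox{for }y=u\mbox{ and for }y=v .
\end{equation}
If $s=0$, this says that $(1-y)^{h-1}$ is the proportion of isolated vertices in $H$, which can hold for only one $y$. The case $s=1$ is symmetric. So $0<s<1$. Put
\[
L(y)=\rho\log y+(1-\rho)\log(1-y),\qquad t_y=\log\frac{s(1-y)}{y(1-s)},
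\]
\[
\psi(t)=\log\Big(\frac1h\sum_ie^{t(d_i-\rho(h-1))}\Big).
\]
The function $L$ is strictly concave, and $L(u)=L(v)$. Equation (\ref{degree}) becomes
\[
\psi(t_u)=\psi(t_v)=(h-1)\big(L(u)-L(s)\big).
\]

Suppose that $H$ is not regular. Since $\rho(h-1)$ is the average degree, $\psi$ is strictly convex and attains its minimum $0$ at $t=0$. As $t_u\ne t_v$, these two numbers must have opposite signs. This means that $s$ lies strictly between $u$ and $v$. But then $L(s)>L(u)$, which contradicts $\psi\ge0$.

Suppose that $H$ is regular. Then $\psi=0$, so $L(s)=L(u)$ and $s\in\{u,v\}$. By symmetry we may assume $s=v$. The equation for $k=2$ then reads
\[
\rho\,\frac uv+(1-\rho)\frac{1-u}{1-v}=1 .
\]
This forces $u=v$ or $v=\rho$, a contradiction. \qed

\paragraph{Proof of Lemma \ref{key}:} By Lemmas \ref{reduce} and \ref{equal}, we have $p\in\Ex(H)$ if and only if there are $y\in\{p,\op\}$ and $s\in[0,1]\setminus\{y\}$ such that
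\begin{equation}\label{ys}
\binom hk^{-1}\sum_{|A|=k}\Big(\frac sy\Big)^{\partial(A)}\Big(\frac{1-s}{1-y}\Big)^{k(h-k)-\partial(A)}=1\qquad\mbox{for all }k .
\end{equation}

We first rule out $s=0$; the case $s=1$ follows by taking complements. If $s=0$, then $(1-y)^{k(h-k)}$ is the proportion of $k$-sets with $\partial(A)=0$. The cases $k=1,2$ show that $(1-y)^2$ is rational, say with denominator $b\ge2$. Also $(1-y)^{h-1}=i/h$ for an integer $i$. Therefore $b^{h-1}$, which is the denominator of $(i/h)^2$, is a perfect square dividing $h^2$. This is impossible for $h\ge7$, where $2^{h-1}>h^2$, and by inspection it is impossible for $h=4,5,6$.

For $0<s<1$, put $x=\frac{s(1-y)}{y(1-s)}\ne1$ and $w=\frac{1-y}{1-s}$. Then (\ref{ys}) is exactly (\ref{crit}), and $w=1+y(x-1)$. So $x$ is critical and $y=y(x)$. Conversely, if $x$ is critical, then $y=y(x)$ and $s=yx/w$ are distinct numbers in $(0,1)$ that satisfy (\ref{ys}). \qed

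\section{Rational Densities}\label{SecRat}

In this section we prove Theorem \ref{thrational}. By Theorem \ref{thsmall} we may assume that $h\ge6$ is even. Suppose that $p\in\Ex(H)$ is rational. By Section \ref{SecMain}, there are algebraic numbers $x\ne1$ and $w$ satisfying (\ref{crit}), with $y=(w-1)/(x-1)\in\{p,\op\}$.

Let $\ell$ be a prime dividing the denominator of $p$. Extend the $\ell$-adic valuation to a valuation $\nu$ of $\mathbb Q(x,w)$, with $\nu(\ell)=1$. We have $\nu(\delta_H(y))=\nu(\delta_H(p))=\binom h2\nu(p)<0$. This forces $\nu(y)<0$, and then $\nu(y)=\nu(p)\le-1$. Thus, with
\[
\lambda=\nu(w-1),\qquad\mbox{we have}\qquad\nu(x-1)\ge\lambda+1 .
\]
So $x$ is $\ell$-adically closer to $1$ than $w$ is. We will show that this is incompatible with (\ref{crit}), by comparing the finite differences in $k$ of its two sides.

We will use Kummer's theorem, which says that $\nu\binom hi$ is the number of carries when $i$ and $h-i$ are added in base $\ell$. In particular, $\nu\binom hi\le\log_\ell h$.

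\subsection{A lower bound for the differences}

\begin{claim}
We have $\lambda\ge0$ and $\nu(x)=\nu(w)=0$.
\end{claim}

\paragraph{Proof:} For some $0<k<h$, the equation (\ref{crit}) expresses $Mw^q$ as a sum of $M$ powers of $x$, where $q=k(h-k)$, the exponents lie in $[0,q]$, and $\ell\nmid M$. Indeed, if $h$ is not a power of $\ell$, choose $k$ with $\ell\nmid\binom hk$. If it is, then $\ell=2$. In that case take $k=h/2$ and pair each set with its complement, so that $M=\frac12\binom h{h/2}$ is odd.

If $\lambda<0$, then $\nu(Mw^q)=q\lambda$, while the sum has valuation at least $q\min(0,\lambda+1)>q\lambda$. Hence $\lambda\ge0$ and $\nu(x-1)\ge1$. The sum is then congruent to $M$ modulo $x-1$, so $\nu(w)=0$. \qed

\bigskip

Let $f(k)=w^{k(h-k)}$, let $\Delta$ be the forward difference operator, and put
\[
c_j=(\Delta^jf)(0)=\sum_k(-1)^{j-k}\binom jkf(k).
\]
Set $\theta=\lambda+1$ if $\ell$ is odd, and $\theta=\lambda+2$ if $\ell=2$.

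\begin{lemma}\label{lower}
For $0\le j\le h$ we have $\nu(c_j)\ge\lceil j/2\rceil\theta-\nu\binom hj$.
\end{lemma}

\paragraph{Proof:} Let $F(t)$ be the expectation of $x^{\partial(A)}$ when $A$ contains each vertex independently with probability $t$. By (\ref{crit}) and Newton's formula $f(k)=\sum_jc_j\binom kj$, we have $F(t)=\sum_jF_jt^j$ with $F_j=\binom hjc_j$.

Let $\chi_i$ be the indicator of the event $i\in A$. Then
\[
x^{\partial(A)}=\prod_i\big(1+(x^{d_i}-1)\chi_i\big)\prod_{ij\in E(H)}\big(1+(x^{-2}-1)\chi_i\chi_j\big).
\]
Here $\nu(x^{d_i}-1)\ge\theta/2$ and $\nu(x^{-2}-1)\ge\theta$. A term of the expansion that involves exactly $j$ vertices therefore has a coefficient of valuation at least $j\theta/2$, and it contributes this coefficient to $F_j$. Thus $\nu(F_j)\ge j\theta/2$, which settles the case of even $j$.

For odd $j$, the identity $F(t)=F(1-t)$ gives $2F_j=-\sum_{i>j}\binom ijF_i$. This suffices if $\ell$ is odd. If $\ell=2$, then every term on the right has valuation at least $(j+1)\theta/2+1$, because $\binom{j+1}j$ is even and $\theta\ge2$. \qed

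\bigskip

In the remaining two subsections we contradict Lemma \ref{lower}.

\subsection{The case $\lambda>1/2$}

Write $\omega=w-1$ and $q(k)=k(h-k)$. For $2r\le h$, the binomial theorem gives
\[
c_{2r}=\sum_ia_i\omega^i,\qquad a_i=\Big(\Delta^{2r}\binom{q(\cdot)}i\Big)(0)\in\mathbb Z .
\]
Now $i!\binom{q(k)}i$ is a polynomial in $k$ of degree $2i$, with integer coefficients and leading coefficient $(-1)^i$. Therefore
\begin{equation}\label{ai}
a_i=0\ \mbox{ for }i<r,\qquad a_r=(-1)^r\frac{(2r)!}{r!},\qquad(2r)!\ \mbox{ divides }\ i!\,a_i .
\end{equation}

\paragraph{Odd $\ell$.} If $h<2\ell$, then $\ell\ge5$, and we take $r=2$. Since $a_2=12$, we have $\nu(c_4)=2\lambda$. But $\nu\binom h4\le1$, so Lemma \ref{lower} gives $\nu(c_4)\ge2\lambda+1$, a contradiction.

If $h\ge2\ell$, let $r\ge\ell$ be the largest power of $\ell$ with $2r\le h$. We have $\nu(r!)=\frac{r-1}{\ell-1}$ and $\nu((2r)!)=2\nu(r!)$, while $\nu(i!)\le\frac{i-1}{\ell-1}$ for all $i\geq 1$. So for $i>r$, (\ref{ai}) gives
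\[
\nu(a_i\omega^i)-\nu(a_r\omega^r)\ge(i-r)\Big(\lambda-\frac1{\ell-1}\Big)>0 .
\]
Hence $\nu(c_{2r})=r\lambda+\frac{r-1}{\ell-1}$. Since $h<2\ell r$, Kummer's theorem gives $\nu\binom h{2r}\le1$. Lemma \ref{lower} then gives $\nu(c_{2r})\ge r\lambda+r-1$, a contradiction.

\paragraph{The prime $\ell=2$.} Take $r=h/2$. We need a sharper estimate of the coefficients $a_i$.

\begin{claim}\label{gauss}
For every $i$ we have $\nu(a_i)+i/2\ge3r/2$.
\end{claim}

\paragraph{Proof:} In this proof we treat $\omega$ as an indeterminate, with $w=1+\omega$. Let $\nu'$ be the Gauss valuation on $\mathbb Q(\omega)$ defined by $\nu'(\sum g_i\omega^i)=\min_i(\nu(g_i)+i/2)$. We must show that $\nu'(c_{2r})\ge3r/2$.

We have $\nu'(w)=0$ and $\nu'(w^n-1)\ge1/2$ for all integers $n$. By repeated squaring, $\nu'(w^n-1)$ is at least $1$, $2$, $3$ when $n$ is divisible by $2$, $4$, $8$, respectively.

Put $\epsilon_0=\epsilon_2=1$ and $\epsilon_1=-2$. Since $\Delta^{2r}=(\Delta^2)^r$,
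\[
c_{2r}=\sum_{n\in\{0,1,2\}^r}\ \prod_t\epsilon_{n_t}f(n_t)\prod_{t<t'}\big(1+(w^{-2n_tn_{t'}}-1)\big).
\]
Expand the last product as a sum over graphs $\Gamma$ on $[r]$, and fix $\Gamma$. Summing over $n_t$ at an isolated vertex $t$ of $\Gamma$ gives the factor
\[
c_2=2(1-w^{h-1})+(w^{2h-4}-1).
\]
As $h$ is even, this factor has valuation at least $3/2$.

In a non-zero term, every other vertex $t$ has $n_t\in\{1,2\}$. An edge $tt'$ of $\Gamma$ gives a factor of valuation at least $(n_t-\frac12)+(n_{t'}-\frac12)$. So each non-isolated vertex accounts for at least $n_t-\frac12+\nu(\epsilon_{n_t})=3/2$. Summing over the $r$ vertices proves the claim. \qed

\bigskip

We have $\nu(a_r)=r$ by (\ref{ai}). For $i>r$, Claim \ref{gauss} gives
\[
\nu(a_i\omega^i)\ge\frac{3r}2+i\Big(\lambda-\frac12\Big)>r(\lambda+1)=\nu(a_r\omega^r).
\]
So $\nu(c_h)=r(\lambda+1)$, whereas Lemma \ref{lower} gives $\nu(c_h)\ge r(\lambda+2)$. This is a contradiction.

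\subsection{The case $0\le\lambda\le1/2$}

Suppose first that $\ell$ is odd and $\nu(w+1)>0$. Since $h$ is even, $f(k)$ is congruent to $(-1)^k$ modulo $w+1$. Then $c_h$ is congruent to $2^h$, so $\nu(c_h)=0$, contradicting Lemma \ref{lower}.

In all other cases, the number $z=w^{-2}-1$ has $\nu(z)=\lambda$ if $\ell$ is odd, and $\nu(z)=2\lambda$ if $\ell=2$. Apply $\Delta^j$ at $0$ to the identity $f(k+1)=w^{h-1}(1+z)^kf(k)$, and put $b_i=c_i/z^i$. This gives
\begin{equation}\label{rec}
b_j+zb_{j+1}=w^{h-1}\sum_{i=0}^j\binom ji(1+z)^ib_i .
\end{equation}
Let $\mu$ be the minimum of $\nu(b_i)$ over $0\le i\le h$. Let $I$ be the set of indices attaining it, and let $n=\max I$.

\begin{claim}
We have $\mu\le-\lambda$ and $n\ge h/2$.
\end{claim}

\paragraph{Proof:} If $\lambda=0$, then $\mu\le\nu(b_0)=0$. Let $\lambda>0$. For odd $\ell$, (\ref{ai}) gives $\nu(c_2)=\lambda$, so $\nu(b_2)=-\lambda$. For $\ell=2$, the number $c_1=w^{h-1}-1$ has valuation $\lambda$ because $h-1$ is odd, so $\nu(b_1)=-\lambda$.

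Now suppose that $n<h/2$, so that $2n+2\le h$. Consider the polynomial
\[
B(j)=\sum_{i\le n}\binom ji(1+z)^ib_i .
\]
By (\ref{rec}) and the choice of $n$, we have $\nu(B(j))>\mu$ for $j=n+1,\ldots,2n+1$. But the $n$th difference of these $n+1$ values is $(1+z)^nb_n$, which has valuation $\mu$. This is a contradiction. \qed

\bigskip

For $i\in I$ with $i\ge3$, Lemma \ref{lower} now gives
\begin{equation}\label{last}
\nu\binom hi\ \ge\ \lceil i/2\rceil\theta-i\nu(z)-\mu\ \ge\ \lceil i/2\rceil\theta-i\nu(z)+\lambda\ \ge\ g(i),
\end{equation}
where
\[
g(i)=\begin{cases}(i+2)/4&i\mbox{ even},\\ (i+5)/4&i\mbox{ odd and }\ell\mbox{ odd},\\ (i+7)/4&i\mbox{ odd and }\ell=2.\end{cases}
\]
The last step of (\ref{last}) holds because the third expression is non-increasing in $\lambda$ and equals $g(i)$ at $\lambda=1/2$. When $\ell=2$ that expression is strictly decreasing. We apply (\ref{last}) with $i=n$, recalling that $n\ge3$ and $n\le h\le2n$.

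\paragraph{Odd $\ell$.} We have $\nu\binom hn\le\lfloor\log_3(2n)\rfloor$, which is smaller than $g(n)$ for every $n\ge3$ except $n=6$. If $n=6$, then $\binom h6\in\{1,28,210,924\}$, so $\nu\binom h6\le1<g(6)$. In both cases (\ref{last}) fails.

\paragraph{The prime $\ell=2$.} We first check that $\nu\binom hn\le g(n)$. For odd $n$ this follows from $\lfloor\log_2(2n)\rfloor\le(n+7)/4$. For even $n$ we have $\nu\binom hn=\nu\binom{h/2}{n/2}\le\lfloor\log_2n\rfloor$, which is at most $(n+2)/4$ unless $n\in\{4,8\}$. These two values are covered by the following consequence of Kummer's theorem:
\begin{equation}\label{pow}
\nu\binom ht\le1\qquad\mbox{if $t$ is a power of $2$ and }t\le h\le2t .
\end{equation}

So equality holds throughout (\ref{last}) for $i=n$, which forces $\lambda=1/2$ and $\mu=-1/2$. In particular $1\in I$ and $0\notin I$.

Let $t\ge4$ be the largest power of $2$ with $t\le h-2$. Since $h$ is even, $h\le2t$. Consider (\ref{rec}) with $j=t+1$, modulo elements of valuation greater than $\mu$. Both $z$ and $w-1$ have positive valuation, and $\binom{t+1}i$ is odd only for $i=0,1,t,t+1$. Hence
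\[
b_{t+1}\equiv b_0+b_1+b_t+b_{t+1}.
\]
It follows that $t\in I$. Now (\ref{last}) gives $\nu\binom ht\ge(t+2)/4>1$, contradicting (\ref{pow}). This completes the proof of Theorem \ref{thrational}. \qed

\bigskip

The parity of $h$ is essential to this method. For odd $h$ all the exponents $k(h-k)$ are even, so (\ref{crit}) does not change when $w$ is replaced by $-w$. Our argument then gives no contradiction when $w$ is $\ell$-adically close to $-1$.

\begin{thebibliography}{99}

\bibitem{AFKS} N. Alon, E. Fischer, M. Krivelevich and M. Szegedy, Efficient testing of large graphs, Combinatorica 20 (2000), 451--476.

\bibitem{CGW} F. R. K. Chung, R. L. Graham and R. M. Wilson, Quasi-random graphs, Combinatorica 9 (1989), 345--362.

\bibitem{CFS} D. Conlon, J. Fox and B. Sudakov, Hereditary quasirandomness without regularity, arXiv:1611.02099.

\bibitem{E} P. Erd\H{o}s, On a lemma of Littlewood and Offord, Bull. Amer. Math. Soc. 51 (1945), 898--902.

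\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, On the distribution of roots of polynomials, Ann. of Math. 51 (1950), 105--119.

\bibitem{J} S. Janson, Quasi-random graphs and graph limits, European J. Combin. 32 (2011), 1054--1083.

\bibitem{SY} A. Shapira and R. Yuster, The effect of induced subgraphs on quasi-randomness, Random Structures Algorithms 36 (2010), 90--109.

\bibitem{SS} M. Simonovits and V. T. S\'os, Szemer\'edi's partition and quasirandomness, Random Structures Algorithms 2 (1991), 1--10.

\bibitem{SSn} M. Simonovits and V. T. S\'os, Hereditarily extended properties, quasi-random graphs and not necessarily induced subgraphs, Combinatorica 17 (1997), 577--596.

\bibitem{SSi} M. Simonovits and V. T. S\'os, Hereditary extended properties, quasi-random graphs and induced subgraphs, Combin. Probab. Comput. 12 (2003), 319--344.

\bibitem{Sz} E. Szemer\'edi, Regular partitions of graphs, in: Probl\`emes combinatoires et th\'eorie des graphes, CNRS, Paris (1978), 399--401.

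\bibitem{T} A. Thomason, Pseudo-random graphs, Ann. Discrete Math. 33 (1987), 307--331.

\bibitem{WWY} G. Wang, L. Wang and J. Yue, Quasirandomness from balanced and repeated subgraph counts, arXiv:2610.28124.

\bibitem{Y} J. Yue, Linear hereditary quasirandomness, arXiv:2610.39317.

\end{thebibliography}

\end{document}
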